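\documentclass[11pt,leqno]{article}
\usepackage[vmargin=28mm,hmargin=32mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\one}{\mathbf 1}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\begin{document}
\title{Enlargeable Foliations and the Monodromy Groupoid:\\ Maximal and Reduced Indices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Rosenberg index of a leafwise area-enlargeable spin foliation has infinite order, with no condition in the transverse directions. For leafwise enlargeable foliations with Hausdorff monodromy groupoid, the same holds in the reduced $C^*$-algebra. Both hypotheses of the second statement are needed. The reduced index vanishes for a codimension one foliation of a torus, and for a closed area-enlargeable spin manifold. That manifold is therefore not enlargeable.
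\end{abstract}

\section{Introduction}

Enlargeability \cite{GL} and the Rosenberg index both obstruct positive scalar curvature, and both make sense along the leaves of a foliation. Throughout, $F$ is a foliation of rank $p$ on a closed connected Riemannian $n$-manifold $M$, and $G$ is its monodromy groupoid. If $F$ is spin, the leafwise Dirac operator has an index $[\alpha]\in K_p(C^*G)$ in the maximal $C^*$-algebra \cite{SY1}. We write $[\alpha]_r$ for its image in $K_p(C^*_rG)$.

\begin{definition}
The foliation is \emph{leafwise enlargeable} \cite{Zh} if for every $\varepsilon>0$ there are a connected oriented covering $\bar M\to M$ and a smooth map $f:\bar M\to S^n$ such that
\begin{itemize}
\item $f$ is constant outside a compact set and has nonzero degree;
\item $|f_*v|\le\varepsilon|v|$ for all $v$ tangent to the lifted foliation $\bar F$.
\end{itemize}
It is \emph{leafwise area-enlargeable} if the second condition is weakened to $|f_*v\wedge f_*w|\le\varepsilon|v\wedge w|$ on $\bar F$.

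A Hermitian bundle with connection on $\bar M$ is \emph{$\varepsilon$-flat} if it is trivialized, together with its connection, outside a compact set, and its curvature satisfies $\|R(v,w)\|\le\varepsilon|v\wedge w|$ on $\bar F$. For even $n$, the foliation has \emph{infinite $K$-area} (cf.\ \cite{Gr}) if for every $\varepsilon$ some $\bar M$ carries an $\varepsilon$-flat bundle with a nonzero Chern number. For odd $n$ we ask this of $M\times S^1$, with the circle as a new transverse direction.
\end{definition}

Each of the three properties implies the next. For the second implication, pull back a bundle from the sphere. Su and Yi proved the following.

\begin{theorem}[\cite{SY1,SY2}]\label{thm-SY}
If $F$ is spin and leafwise enlargeable by maps whose Lipschitz constants on all of $T\bar M$ are bounded independently of $\varepsilon$, then $[\alpha]\neq0$.
\end{theorem}

Our first result weakens the hypothesis and strengthens the conclusion.

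\begin{theorem}\label{thm-main}
Let $F$ be spin.
\begin{enumerate}[\rm(a)]
\item If $(M,F)$ has infinite $K$-area, for instance if it is leafwise area-enlargeable, then $[\alpha]$ has infinite order.
\item If $(M,F)$ is leafwise enlargeable and $G$ is Hausdorff, then $[\alpha]_r$ has infinite order.
\end{enumerate}
\end{theorem}

The transverse bound is a real restriction. The flow $(e^{it}z,e^{i\sqrt2t}w)$ on $S^3$ is leafwise enlargeable, because it has arbitrarily long flow boxes. It does not satisfy the hypothesis of Theorem~\ref{thm-SY}: the maps would subconverge to a map that depends only on $|z|$, and so has degree zero.

One would like to have the conclusion of (b) under the hypothesis of (a). This fails for two independent reasons.

\begin{theorem}\label{thm-nonH}
For every closed connected spin manifold $N$ of dimension at least $5$, the product $N\times S^1$ has a spin foliation of codimension one with $[\alpha]_r=0$. For $N$ a torus, this foliation satisfies the hypothesis of Theorem~\ref{thm-SY}.
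\end{theorem}

\begin{theorem}\label{thm-area}
For every $n\ge4$ there is a closed area-enlargeable spin $n$-manifold $M$ whose Rosenberg index vanishes in $K_n(C^*_r\pi_1M)$.
\end{theorem}

In Theorem~\ref{thm-area} we have $F=TM$, so $G$ is Hausdorff. The following table therefore records in every case whether the index must be nonzero.
\[
\begin{array}{l|ccc}
 & C^*G & C^*_rG,\ G\text{ Hausdorff} & C^*_rG,\ G\text{ arbitrary}\\ \hline
\text{leafwise enlargeable} & \text{yes}&\text{yes}&\text{no}\\
\text{leafwise area-enlargeable} & \text{yes}&\text{no}&\text{no}
\end{array}
\]
Theorem~\ref{thm-area} has two further consequences. By Theorem~\ref{thm-main}(b), \emph{a closed area-enlargeable manifold need not be enlargeable}. By Theorem~\ref{thm-main}(a), \emph{the reduced assembly map of a finitely presented group need not be rationally injective}.

\subsection{Previous approaches}

For $F=TM$, the maximal index of area-enlargeable manifolds was treated by Hanke and Schick \cite{HS}. The reduced index of enlargeable manifolds was treated by Hanke, Kotschick, Roe and Schick \cite{HKRS}, who point out that neither result contains the other. Theorem~\ref{thm-area} shows that the two cannot be combined.

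Su and Yi assemble almost flat bundles into one leafwise flat Hilbert module bundle, and then apply the transverse fundamental class of Connes \cite{Co1}. We keep the bundles separate and assemble only their parallel transports, as in \cite{CGM}. This needs no transverse estimate.

\subsection{Difficulty with non-Hausdorff groupoids}

If $G$ is not Hausdorff, leafwise loops of bounded length may bound only very large discs, so small curvature does not force small holonomy. We therefore define parallel transport chart by chart. We also need a transverse class on the algebras of the monodromy groupoid. We construct it following \cite{Co1}; see \cite{HiS} for maximal algebras of holonomy groupoids. In the reduced case the construction uses Hausdorffness. Theorem~\ref{thm-nonH} rests on a projection of the kind found for non-Hausdorff groupoids in \cite{HLS}.

\subsection{Difficulty with area}

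The closest work to Theorem~\ref{thm-area} is the preprint \cite{O1}. It gives a finitely generated torsion-free group in whose reduced algebra the Bott class of a homologically nontrivial $\Z^2$ vanishes. It does not assert finite presentation, which a closed manifold requires.

The overall scheme of Subsections~\ref{sec-swindle}--\ref{sec-vanish} is due to \cite{O1}: a layered expander with voltages, small cancellation, disjoint domains in sheets with a forest left over, and an Eilenberg swindle. Torsion is used in the companion paper \cite{O2}, and we do not claim the idea of selecting subgraphs by linear codes as ours. Our construction differs in having voltages in a product with $\Z^2$ as a direct factor. This yields a bounded integral cochain, which survives a Higman embedding and produces the area-contracting maps. No result of \cite{O1,O2} is assumed. Our group has torsion, and we do not know whether Theorem~\ref{thm-area} can be achieved with finite coverings $\bar M$.

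\section{Nonvanishing of the index}

Subsection~\ref{sec-charts} contains a gluing lemma. It is applied to almost flat bundles in Subsection~\ref{sec-flat} and to the transverse class in Subsection~\ref{sec-transverse}. Theorem~\ref{thm-main} is deduced in Subsection~\ref{sec-chern}.

\subsection{Homomorphisms defined on charts}\label{sec-charts}

For $C^*$-algebras $B_k$ put $Q(B_k)=\prod B_k/\bigoplus B_k$. Lifting projections and unitaries gives a natural homomorphism
\[
\kappa:K_*(Q(B_k))\longrightarrow\prod K_*(B_k)\Big/\bigoplus K_*(B_k).
\]
Our groupoids $H$ are second countable, locally compact and locally Hausdorff, with Hausdorff unit space and a Haar system. As usual, $C_c(H)$ is the span of the spaces $C_c(O)$ for Hausdorff open sets $O$, and $\|\cdot\|_I$ is the $I$-norm.

\begin{lemma}[cf.\ {\cite[Appendix B]{BM}}]\label{lem-glue}
Cover $H$ by Hausdorff open sets $O$. Let $\Phi_O:C_c(O)\to B$ be linear maps to a $C^*$-algebra that agree on each $C_c(O\cap O')$ and satisfy $\|\Phi_Of\|\le\|f\|_I$. Then they define a linear map $\Phi$ on $C_c(H)$. If $\Phi$ is a $*$-homomorphism, it extends to $C^*H$.
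\end{lemma}

\begin{proof}
Let $f=\sum_{j\le m}f_j$, where $f_j\in C_c(V_j)$ and $V_j$ is open and relatively compact in $O_j$. Suppose $|f|\le\delta$ outside $\bigcup_{j<m}V_j$, with $\delta>0$. Then $\{|f_m|\ge2\delta\}$ is a compact subset of that union. So $f_m=f'+\sum_{j<m}g_j$ with $|f'|\le2\delta$ and $g_j\in C_c(V_m\cap V_j)$. Replace $f_j$ by $f_j+g_j$ and discard $f'$. This eliminates $V_m$, and changes both $f$ and $\sum\Phi_{O_j}f_j$ by $O(\delta)$. By induction,
\[
\Big\|\sum\Phi_{O_j}f_j\Big\|\le C(V_1,\dots,V_m)\sup|f| ,
\]
so $\Phi$ is well defined.

If $f$ vanishes off a compact set covered by $V_1,\dots,V_l$, the other $V_j$ can be eliminated first, with arbitrarily small $\delta$. The constant then depends only on the compact set. Thus $\Phi$ is continuous for the inductive limit topology. Such a representation is $I$-norm bounded by Renault's disintegration theorem \cite[Section 7]{MW}.
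\end{proof}

\subsection{Almost flat bundles}\label{sec-flat}

Let $\mathbb G=F\times\{0\}\sqcup G\times(0,1]$ be the adiabatic groupoid, with its projection $\pi:\mathbb G\to G$. For a locally compact $G$-space $X\to M$, let $G_X$ and $\mathbb G_X$ be the action groupoids and $F_X$ the pullback of $F$. Evaluation at $0$ is an isomorphism in $K$-theory, and we put
\[
\Ind_X=(\mathrm{ev}_1)_*(\mathrm{ev}_0)_*^{-1}:K^*(F_X^*)\longrightarrow K_*(C^*G_X).
\]
This is natural for proper equivariant maps and for open subgroupoids. By \cite{MP}, $[\alpha]=\Ind_M(\sigma)$, where $\sigma\in K^p(F^*)$ is the Thom class.

\begin{proposition}\label{prop-twist}
Let $E_k\to\bar M_k$ be $\varepsilon_k$-flat, with $\varepsilon_k\to0$. If $m[\alpha]=0$, then
\[
m\Ind_{\bar M_k}\big(\sigma\cdot([E_k]-\rk E_k)\big)=0\quad\text{for all large }k.
\]
The same implication holds in the reduced algebras if $E_k=f_k^*E$, where $E\subset S^n\times\C^N$ has the induced connection and the leafwise Lipschitz constants of the $f_k$ tend to zero.
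\end{proposition}

\begin{proof}
Let $X_k=\bar M_k\sqcup M$ be the fibrewise one-point compactification. The bundle $E_k$ and its parallel transport extend to $X_k$. Write $E_k$ as the range of a projection $p_k\in M_{N_k}(C(X_k))$.

Cover $G$ by Hausdorff open sets $U$, each with a smooth family $c_U(\gamma)$ of leafwise paths representing its elements. A leafwise null-homotopy can be pushed to nearby leaves. Hence, in a smooth family of leafwise null-homotopic loops, the loops over a compact set of parameters bound leafwise discs of bounded area. It follows that
\begin{equation}\label{eq-hol}
\text{the holonomy of $E_k$ around all lifts of these loops is }1+O(\varepsilon_k).
\end{equation}

Cover $\mathbb G$ by Hausdorff open sets $O$, each with a chosen $U\supset\pi(O)$. For $f\in C_c(O)$ define $\phi_k(f)\in M_{N_k}(C^*\mathbb G_{X_k})$ by
\[
\phi_k(f)(g,x)=f(g)\cdot\big(\text{transport in $E_k$ along the lift of $c_U(\pi g)$ from $x$}\big).
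\]
Then $\|\phi_k(f)\|\le\|f\|_I$. For $f\in C_c(O\cap O')$ the two definitions differ by $O(\varepsilon_k)$, by \eqref{eq-hol}. Lemma~\ref{lem-glue} gives a linear map $\Phi$ to $Q(M_{N_k}(C^*\mathbb G_{X_k}))$.

To check multiplicativity we may assume, by partitions of unity, that each of $\operatorname{supp}f_1$, $\operatorname{supp}f_2$ and their product lies in a member of the cover. The composable pairs in the supports form a compact set. By \eqref{eq-hol}, the kernel of $\phi_k(f_1)\phi_k(f_2)-\phi_k(f_1*f_2)$ is bounded by $O(\varepsilon_k)\,|f_1|*|f_2|$. Adjoints are treated in the same way. So $\Phi$ extends to $C^*\mathbb G$.

The same construction on $G$ gives $\Phi^1$ with $\mathrm{ev}_1\Phi=\Phi^1\mathrm{ev}_1$. At $0$ the paths are null-homotopic loops, so $\mathrm{ev}_0\Phi(f)$ is represented by the sequence $\mathrm{ev}_0(f)\,p_k$. Therefore
\begin{equation}\label{eq-twist}
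\kappa\,\Phi^1_*[\alpha]=\big[\Ind_{X_k}(\sigma\cdot[E_k])\big]_k .
\end{equation}
Thus $m$ kills $\Ind_{X_k}(\sigma\cdot[E_k])$ for large $k$. It kills $\Ind_{X_k}(\sigma)$ by naturality. Finally, $K_*(C^*G_{\bar M_k})\to K_*(C^*G_{X_k})$ is injective, because the quotient map to $C^*G$ is split by the pullback $\iota_k:C^*G\to C^*G_{X_k}$.

In the second situation take $p_k=p_E\circ f_k$. Transport along paths of bounded length then differs by $o(1)$ from the product of the projections at the two ends. So $\Phi^1(f)$ is represented by $p_k\iota_k(f)p_k$. As $\iota_k$ is contractive for the reduced norms, $\Phi^1$ and the split extension both descend to the reduced algebras, and the argument is unchanged.
\end{proof}

\subsection{The transverse Bott class}\label{sec-transverse}

Let $\bar G$ be the monodromy groupoid of a transversally oriented foliation of codimension $q$ on a possibly noncompact manifold. A foliation chart gives an inclusion $\mathcal K\otimes C_0(\R^q)\subset C^*\bar G$. Let $b\in K_q(C^*\bar G)$ be the image of the Bott generator.

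\begin{proposition}\label{prop-bott}
The class $b$ has infinite order. If $\bar G$ is Hausdorff, so does its image in $K_q(C^*_r\bar G)$.
\end{proposition}

\begin{proof}
By Morita equivalence, replace $\bar G$ by the \'etale groupoid $\mathcal G$ over a complete transversal $T$ that is a disjoint union of oriented copies of $\R^q$. The class $b$ comes from one copy $T_0$. The derivative is a homomorphism from $\mathcal G$ to $L=GL_q^+(\R)$.

\emph{A Thom map.} Let $Y$ be an $L$-manifold that is $SO(q)$-diffeomorphic to an orthogonal representation. The signature symbol of $Y$, or of $Y\times\R$, is an $SO(q)$-equivariant lift of a nonzero multiple of the Bott class. Restriction from $KK^L$ to $KK^{SO(q)}$ is surjective \cite[Section 5]{Ka}, so this multiple lifts to $KK^L_*(\C,C_0(Y))$.

Pull it back to $\mathcal G$ and apply descent, which exists for both completions of a locally Hausdorff groupoid \cite[Section 7]{Ma}. With $\mathcal H=\mathcal G\ltimes(T\times Y)$, we obtain a map $K_*(C^*\mathcal G)\to K_{*+\dim Y}(C^*\mathcal H)$ and its reduced analogue. Over $T_0$ it is an exterior product. So it sends $b$ to a nonzero multiple of the Bott class $b'$ of $T_0\times Y$. It suffices to show that $b'$ has infinite order for one choice of $Y$.

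\emph{The maximal algebra.} Take $Y=(\R^q)^*$, so that $T\times Y=T^*T$. Quantization with parameter $1/k$ defines a homomorphism $\theta:C_0(T^*T)\to Q(\mathcal K(L^2T))$, where $L^2T$ consists of half-densities. It is $C_0(T)$-linear and invariant under changes of coordinates \cite[Chapters 4 and 9]{Zw}. Moreover, $\kappa\theta_*$ sends the Bott class to $\pm[1,1,\dots]$ \cite[II.5]{Co2}.

An open bisection $W$ of $\mathcal G$ defines a partial isometry $u_W$ of $L^2T$, with $u_Wu_{W'}=u_{WW'}$. The range map identifies $f\in C_c(W\times Y)$ with a function $a$ on $T^*T$. Send $f$ to $\theta(a)u_W$. These maps agree on overlaps by $C_0(T)$-linearity, and respect products and adjoints by coordinate invariance. By Lemma~\ref{lem-glue}, $\theta$ extends to $C^*\mathcal H$. Hence $b'$ has infinite order.

\emph{The reduced algebra.} Take $Y=L/SO(q)\times\R^j$, with $j\in\{1,2\}$ chosen so that $P=T\times Y$ has even dimension $N$. The vertical bundle of $P\to T$ and its quotient in $TP$ carry invariant metrics. A splitting gives a metric on $P$.

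Let $\mathcal H$ be Hausdorff. Its compactly supported forms are a differential graded algebra under convolution. Integration over $P$ is a closed graded trace, since $P$ is open \emph{and closed} in $\mathcal H$. Put
\[
\tau(a_0,\dots,a_N)=\int_Pa_0\,da_1\cdots da_N ,\qquad a_i\in C_c^\infty(\mathcal H).
\]
Convolution gives a representation $\rho$ of the forms by bounded operators on $\bigoplus_{z\in P}\ell^2(\mathcal H_z;r^*\Lambda T^*P)$. It need not preserve adjoints. The value of an $N$-form at a unit is a matrix coefficient of $\rho$, and the source of $\operatorname{supp}a_N$ has finite volume. Therefore
\[
\Big|\int_Px_1\,da_1\cdots x_N\,da_N\Big|\le C(a_1,\dots,a_N)\prod\|\rho(x_i)\| .
\]
This says that $\tau$ is an $N$-trace on the completion $B$ of $C_c^\infty(\mathcal H)$ in the norm $\|\rho(\cdot)\|$. By \cite[Theorem 2.7]{Co1}, the pairing of an $N$-trace with idempotents over its domain extends to $K_0(B)$. On a smooth Bott projection it is a nonzero Chern number.

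It remains to compare $B$ with $C^*_r\mathcal H$. Grade $\Lambda T^*P$ by the number of covectors coming from $T$. Then $\rho(a)$ is block triangular, and its diagonal blocks are multiples of the regular representation. So $B$ embeds densely in $C^*_r\mathcal H$, and the spectral radius in $M_l(B^+)$ is at most the reduced norm. If $a\in M_l(B^+)$ is invertible in the reduced algebra, choose $a'$ over $B^+$ close to $a^{-1}$. Then $1-aa'$ and $1-a'a$ have spectral radius less than one, so $a$ is invertible over $B^+$. Hence $K_0(B)=K_0(C^*_r\mathcal H)$.
\end{proof}

\subsection{Chern numbers}\label{sec-chern}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Adding a transverse circle preserves the hypotheses and replaces $[\alpha]$ by $[\alpha]\otimes1$. So let $n$ be even.

Suppose $[\alpha]$ is torsion. Take $\frac1k$-flat bundles $E_k$, each with some Chern number $c_{i_1}\cdots c_{i_s}\ne0$. Following the idea of \cite{Gr}, put $\zeta_k=\prod_l\gamma^{i_l}([E_k]-\rk E_k)$, using the $\gamma$-operations. Its Chern character is the top degree class $c_{i_1}\cdots c_{i_s}$. So $\zeta_k$ is rationally a nonzero multiple of the Bott class $\beta_U$ of a foliation chart $U\subset\bar M_k$.

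On the other hand, $\zeta_k$ is an integral combination of classes $[E']-\rk E'$, where $E'=\bigotimes_l\Lambda^{j_l}E_k$ and $\sum j_l\le n/2$. These bundles are $\frac nk$-flat, and only finitely many such constructions occur. By Proposition~\ref{prop-twist}, $\Ind(\sigma\beta_U)$ is torsion for large $k$. But the index map of the chart is an isomorphism \cite[II.5]{Co2}, so $\Ind(\sigma\beta_U)=\pm b$. Since $\bar M_k$ and $F$ are oriented, this contradicts Proposition~\ref{prop-bott}.

For (b), let $[E]-\rk E$ generate $\widetilde K^0(S^n)$. Its pullback by $f_k$ is $\pm\deg(f_k)\beta_U$. Now use the reduced parts of the same two propositions.
\end{proof}

\section{A foliation with non-Hausdorff groupoid}

In this section we prove Theorem~\ref{thm-nonH}. Let $p=\dim N\ge5$.

\subsection{Construction}

Take a handle decomposition of $N$ with one $0$-handle. Let $P_1^0$ be the union of the handles of index at most $2$, and $P_2^0$ the union of the others. Form the connected sum, at points of the dividing hypersurface, with two copies of $S^p=(D^2\times S^{p-2})\cup(S^1\times D^{p-1})$. This gives $N=P_1\cup_YP_2$ with $Y$ connected. The two new circles give loops $a,b$ in $Y$ that are null-homotopic in $P_1$ and generate a free subgroup of rank two in $\pi_1P_2$.

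Metrics of positive scalar curvature that are products near the boundary extend, as such, over handles of index at most $p-3$ \cite{Ga}. Also $D^2\times S^{p-2}$ has such a metric. So each $P_i$ has one, say $h_i$. Choose a collar $Y\times[-1,1]$ with coordinate $u$ such that $h_i=k_i+du^2$ on the half lying in $P_i$.

On $M=N\times S^1$ put
\[
F=\ker\big(A(u)\,du+B(u)\,dt\big).
\]
Here $A=0$ and $B=1$ outside $\{|u|<\frac12\}$, $A(0)\ne0$, and $B$ vanishes exactly at $u=0$. This foliation is transversally oriented, hence spin. One leaf is $Y\times S^1$. Every other leaf projects diffeomorphically onto the interior of $P_1$ or of $P_2$.

Over the collar, $F$ is the sum of $TY$ and the line spanned by $B\partial_u-A\partial_t$. Give $TY$ the metric $k_i$, and make this field a unit normal to it. The result is a product metric on each leaf, and it matches $h_i$. Thus $F$ has a metric $g_i$ with positive leafwise scalar curvature on the compact saturated set $P_i\times S^1$.

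\subsection{Splitting of the reduced algebra}

Let $M_2=P_2\times S^1$, let $M_1$ be its complement, and let $\chi$ be the characteristic function of $M_1$. Write $\lambda_z$ for the regular representation at $z\in M$.

\begin{proposition}
Multiplication by $\chi$ preserves $C^*_rG$.
\end{proposition}

\begin{proof}
By a partition of unity it suffices to treat $f\in C_c(r^{-1}U)$, where $U=O\times(-1,1)\times S^1$ and $O\subset Y$ is a ball. Transport $a$ and $b$ to all base points in $O$. They define smooth families of leafwise loops based at the points of $U$. So the free group $\langle a,b\rangle$ acts on $r^{-1}U$ by left multiplication. Let $m$ be the average of the actions of $a^{\pm1}$ and $b^{\pm1}$.

Over $M_1$ the action is trivial, so $\lambda_z(m^lf)=\lambda_z(f)$ for $z\in M_1$. For $z\in M_2$ the action is free on each fibre of the covering of the leaf by $G_z$. Kesten's bound gives $\|\lambda_z(m^lf)\|\le(\sqrt3/2)^l\|f\|_r$. Hence $m^lf\to\chi f$ in the reduced norm.
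\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nonH}]
The projection $\chi$ is central. So $C^*_rG=A_1\oplus A_2$, and $\bigoplus_{z\in M_i}\lambda_z$ is faithful on $A_i$. The index does not depend on the metric, so we may compute its $i$-th component with $g_i$. By the Lichnerowicz formula, the Dirac operators on $G_z$, $z\in M_i$, are then uniformly invertible. Both components vanish.
\end{proof}

\section{Construction of an area-enlargeable manifold}

Subsection~\ref{sec-swindle} gives a criterion for a Bott class to vanish. In Subsections~\ref{sec-graph}--\ref{sec-vanish} we build a recursively presented group that satisfies it. Subsection~\ref{sec-higman} passes to a finitely presented group, and Subsection~\ref{sec-manifold} proves Theorem~\ref{thm-area}.

\subsection{A swindle}\label{sec-swindle}

Let $V$ be the $\F_2$-vector space with basis $z_1,z_2,\dots$. For $N\ge0$ let $V_N=\langle z_1,\dots,z_N\rangle$, and let $q_N\in\C V$ be the average over $V_N$. Let $\rho_N\in GL(V)$ permute the three nonzero vectors of $\langle z_{N+1},z_{N+2}\rangle$ cyclically and fix the other $z_i$. With $e_N=q_N-q_{N+1}$, inspection of the four characters of this plane gives
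\begin{equation}\label{eq-double}
e_N=\rho_Ne_{N+1}\rho_N^{-1}+\rho_N^{-1}e_{N+1}\rho_N .
\end{equation}
Put $J=\Z^2\times\langle\rho_0,\rho_1,\dots\rangle$, where $\Z^2=\langle x,y\rangle$ acts trivially on $V$. Put $k_N=2^{N+1}-2$, so that $k_0=0$ and $k_{N+1}=2(k_N+1)$.

For commuting unitaries $U,Y$ and a projection $e$ commuting with both, let $\beta(U,Y;e)$ be the image of the rank zero Bott generator under the homomorphism from $C(T^2)$ defined by $Ue$ and $Ye$. It is additive in $e$, and additive for products of commuting $U$'s. By \eqref{eq-double} and induction on $N$,
\begin{equation}\label{eq-base}
\beta(x^{k_N},y;e_N)+\beta(x,y;q_N)=\beta(x,y;1)\quad\text{in }K_0(C^*(V\rtimes J)).
\end{equation}

Fix $N_0$, and consider the following matrices over $\C[V\rtimes J]$, indexed by $N\ge N_0$:
\begin{equation}\label{eq-model}
\begin{gathered}
X=\operatorname{diag}(q_Nx^{k_N}),\quad X'=\operatorname{diag}(q_Nx),\quad Y=\operatorname{diag}(q_Ny),\\
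Z=\operatorname{diag}(q_N\rho_N),\quad T=\sum_Nq_{N+1}\kb{N}{N+1}.
\end{gathered}
\end{equation}
The first four are commuting unitaries in the corner $I=\operatorname{diag}(q_N)$. The projections $E=I-TT^*$, $E'=TET^*$ and $\Pi=I-T^*T$ commute with each other and with $X,X',Y$. Moreover
\[
TX=(XX')^2T,\quad TX'=X'T,\quad TY=YT,\quad E=ZE'Z^*+Z^*E'Z .
\]

\begin{definition}
Let $V\rtimes J$ act unitarily on a Hilbert space. A \emph{tower} consists of operators $X,X',Y,Z,T$ satisfying all $*$-polynomial relations without constant term that hold among the matrices \eqref{eq-model}, for some $N_0$, and an operator $W$ with
\begin{gather*}
W^*W=\Pi,\quad WW^*=q_{N_0},\quad WEW^*=e_{N_0},\\
WX=x^{k_{N_0}}W,\quad WX'=xW,\quad WY=yW .
\end{gather*}
\end{definition}

\begin{proposition}\label{prop-swindle}
There is $\varepsilon_0>0$ with the following property. Let $V\rtimes J\to\Gamma_0$ be a homomorphism, and represent $C^*_r\Gamma_0$ faithfully. If some tower has all six members within $\varepsilon_0$ of $C^*_r\Gamma_0$, then $\beta(x,y;1)=0$ in $K_0(C^*_r\Gamma_0)$.
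\end{proposition}

\begin{proof}
Otherwise take counterexamples $\Gamma_0^{(j)}$ with distances tending to zero. The approximants define elements of $Q(C^*_r\Gamma_0^{(j)})$ satisfying the relations listed above exactly. Here $q_{N_0}$, $e_{N_0}$ and $x^{k_{N_0}}$ are read as sequences. Omitting $Y$ from the notation,
\begin{align*}
\beta(X;E)+\beta(X';I)&=\beta(XX';E)+\beta(X';TT^*)\\
&=\beta((XX')^2;E')+\beta(X';TT^*)\\
&=\beta(X;ET^*T)+\beta(X';T^*T).
\end{align*}
The second step uses $Z$, and the third is conjugation by $T$. Hence $\beta(X;E\Pi)+\beta(X';\Pi)=0$. Conjugate by $W$, and apply $\kappa$ and \eqref{eq-base}. This gives $\beta(x,y;1)=0$ for large $j$, a contradiction.
\end{proof}

\subsection{A labelled graph}\label{sec-graph}

Fix a rational $0<\varepsilon<\min(1,\varepsilon_0/5)$ and an integer $d\ge225/\varepsilon^2$, and put $\Delta=12d+2$. From now on $N_0$ is large in terms of these, and $r=\lceil N_0^{1/4}\rceil$. For a finite set $C$, let $\one_C$ be its characteristic function normalized in $\ell^2$.

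We build an oriented graph $\Theta$ on $\bigsqcup_{N\ge N_0}\Theta_N$, where $|\Theta_N|=N^2$. The vertices of $\Theta_N$ have \emph{level} $N$, and an edge has the level of its terminal vertex. Each edge $e$ has a \emph{voltage} $\gamma_e\in J$. There is a ray of edges of voltage $1$ that visits every vertex once, in order of level. For each $N$ there are also six sets of edges starting in $\Theta_N$, called \emph{links}:
\[
\begin{array}{l|cccccc}
\text{kind}&X&X'&Y&Z&Z'&T\\ \hline
\text{target}&\Theta_N&\Theta_N&\Theta_N&\Theta_N&\Theta_N&\Theta_{N+1}\\
\text{voltage}&x^{k_N}&x&y&\rho_N&\rho_{N-N_0}&1
\end{array}
\]
In the associated $J$-cover $\widetilde\Theta$, an edge $e:v\to v'$ lifts to the edges $(g,e):(g,v)\to(g\gamma_e,v')$. The cover is connected, since the ray is a spanning tree and the voltages generate $J$. This is the only purpose of the kind $Z'$.

Given a labelling of the edges, a \emph{piece} is a reduced path in $\Theta$ whose label is also read on a different path, or a lift of such a path. A \emph{cycle} is a nontrivial cyclically reduced closed path.

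\begin{proposition}\label{prop-graph}
There are computable choices of $\Theta$, of a labelling by a set $\mathcal S$ with $|\mathcal S|\le2N_0^2$, of edge weights in $(0,1)$, and of linear maps $m_e:\F_2^r\to V_{\mathrm{level}(e)}$, with the following properties.
\begin{enumerate}[\rm(1)]
\item Degrees are at most $\Delta$. The adjacency matrix $A$ of a link from $\Theta_N$ to $\Theta_{N'}$ satisfies $\|A/d-\kb{\one_{\Theta_N}}{\one_{\Theta_{N'}}}\|\le\varepsilon$.
\item The label of an edge determines its kind, and its colour in a proper edge colouring with $2\Delta$ colours. Each ray edge of level $N_0$ has a label used nowhere else.
\item Pieces have weight less than $1$, and cycles have weight more than $1000$. A piece in a cycle contains less than $1/100$ of its edges.
\item The ball of weighted radius $100$ about a vertex of level $N$ spans a tree with at most $\sqrt N$ vertices, all of level at least $N/2$. This tree is isometrically embedded for the unweighted metric.
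\item For any $\varepsilon^2N^2$ or more edges in a link of level $N$, the images of the $m_e$ span $V_N$.
\item For each lift to $\widetilde\Theta$ of a ball in {\rm(4)}, the sum of the maps $gm_e$ over its edges $(g,e)$ is an injection $\bigoplus\F_2^r\to V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\log N$ for $\lfloor\log_2N\rfloor$. Fix a rational $c>0$ with $(2\Delta)^c\le\sqrt2$, and put $\mu=c/2000$.

\emph{Edges.} Start with the ray, and add the links one at a time in order of $N$. For a new link take $d$ independent uniform permutation matrices of the size of the target. For kind $T$, keep only $N^2$ rows. The sum of $d$ such permutations has norm $2\sqrt{d-1}+o(1)$ on the complement of the constants, in probability \cite{BC}. So the estimate in (1) holds with $\varepsilon/2$, with probability tending to one.

Let $l=c\log N$. Call $v$ bad if a new edge leaving $v$ lies on a simple cycle of length at most $l$. Such a cycle is described by one of at most $(2\Delta)^{l+1}$ sequences of moves from $v$. Expose the permutations along a given sequence. The last new edge must land within distance $l$ of $v$ in the old graph. This has conditional probability at most $\Delta^{l+1}/(N^2-l)$. So $v$ is bad with probability $O(1/N)$, whatever the old graph is. Choose an outcome with the spectral estimate and with $o(N^2)$ bad vertices, and delete the new edges leaving them. Then (1) holds.

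The last vertex of a simple cycle, in the order of the ray, meets a link edge of that cycle. Hence a simple cycle reaching level $N$ has more than $c\log(N-1)$ edges. Give edges of level $N$ the weight $1/(\mu\log N)$. Along a path of bounded weight from level $N$, the level changes by $O(\log N)$ and the weights by a factor $1+o(1)$. This gives (4) and the bound on cycles in (3).

\emph{Labels.} We adapt the method of \cite{Os}. Let $B_j$ be the subgraph spanned by the levels in $[2^j,2^{j+2})$, and let $l_j=\lfloor\mu j/2\rfloor$. Treat the $B_j$ as disjoint graphs, and give their edges random digits in $\{1,\dots,m\}$, one $j$ at a time. At stage $j$, a bad event of length $l_i$ is that a reduced path of length $l_i$ in $B_j$ has the same digits as one in $B_i$, where $i\le j$. For $i=j$ we only consider pairs that never have the same edge in the same position.

An event of length $l$ involves at most $2l$ random digits and has probability at most $m^{-l/2}$. Since $B_i$ has at most $2^{3i+6}$ vertices, each digit is involved in at most $C_0^l$ events of length $l$, where $C_0$ depends only on $\Delta$ and $\mu$. Assign the number $(4C_0)^{-l}$ to each such event. For a given digit these numbers sum to at most $1/3$. The Lov\'asz local lemma therefore avoids all bad events if $m^{-l/2}\le(4C_0)^{-l}(2/3)^{2l}$, that is, if $m\ge81C_0^2$.

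Colour the edges greedily. Label an edge by its kind, its colour, and its digits in the even and the odd block containing it, with a blank if there is none. Refine the labels of the ray edges of level $N_0$ to obtain (2).

Consider a reduced path of length $l_j$ starting at a level $N\in[3\cdot2^{j-1},3\cdot2^j)$. It lies in $B_j$. A path with the same label lies in one block of the same parity. As no bad event occurs, the two paths have the same edge in some position. By the colouring they coincide. So pieces starting at level $N$ have fewer than $\frac12\mu\log N$ edges, and (3) follows.

\emph{The maps $m_e$.} Choose them uniformly, level by level, keeping (6) for the edges chosen so far. At level $N$, a union bound over functionals and sets of edges shows that (5) fails with probability at most $6\cdot2^{N+dN^2-r\varepsilon^2N^2}$. Up to deck transformations, $O(N^3)$ balls are affected. For each of them (6) fails with probability at most $2^{r\sqrt{2N}-N}$. The total is less than one.

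Each step is a finite search under decidable conditions, and it succeeds whatever admissible choices preceded it. So the construction is computable.
\end{proof}

\subsection{Geometry of sheets}\label{sec-sheets}

Let $\Lambda$ be the group generated by $\mathcal S$ whose relators are the labels of the closed paths in $\widetilde\Theta$. Let $\mathcal C$ be its Cayley graph, with edges $(u,s):u\to us$. This subsection applies equally to the group $\bar\Lambda$ defined by the $\Z^2$-cover of $\Theta$, in which the $\rho_N$ are ignored.

By (2) and (3), the graphical small cancellation condition $Gr'(1/100)$ holds. We use two facts from \cite[Section 2]{GS}.
\begin{itemize}
\item Every label-preserving map $\widetilde\Theta\to\mathcal C$ is an isometric embedding with convex image.
\item Every closed path in $\mathcal C$ bounds a \emph{reduced} diagram. Its faces are simple cycles of $\widetilde\Theta$, and its interior arcs are pieces.
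\end{itemize}
The images of these maps are called \emph{sheets}. Fix a base vertex $(1,v_0)$ of $\widetilde\Theta$. The maps are indexed by its image $u\in\Lambda$, and deck transformations give an embedding $J\subset\Lambda$. Let $R_0$ be the sheet with $u=1$. Two maps either differ by a deck transformation, or have only pieces as common reduced paths. So the sheets correspond to $\Lambda/J$.

Geodesics always refer to the unweighted metric. We write $d_R$ for the weighted distance in a sheet $R$.

For a face of a disc diagram with at least two faces, let $e$ and $i$ be its numbers of maximal exterior and interior arcs. Then $i\ge e$, and Euler's formula gives
\begin{equation}\label{eq-euler}
\sum_{\text{faces}}(6-2e-i)\ge6 .
\end{equation}

\begin{lemma}\label{lem-excursion}
If a concatenation of at most three geodesics meets $R$ exactly at its endpoints $w,w'$, then $d_R(w,w')\le11$.
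\end{lemma}

\begin{proof}
We may assume that $w\ne w'$ and, after erasing loops, that the path is simple. Close it by a path $\eta$ in $R$. Choose $\eta$ and a reduced diagram with the fewest edges. By minimality the diagram is a disc, and no face along $\eta$ lies in $R$. So faces meet $\eta$ in pieces. If there is only one face, $\eta$ is a piece.

Otherwise, at most four faces have a corner of the polygon inside an exterior arc. Each contributes at most $6-3e\le4-e$ to \eqref{eq-euler}. For any other face, an exterior arc is either geodesic, and so at most half the perimeter, or a piece in $\eta$. If $e\le1$, or if $e=2$ and one arc is in $\eta$, this forces $i\ge49$. If $e\ge3$, then $6-3e\le-e$. So these faces contribute at most $0$, and at most $-e$ when they have an arc in $\eta$.

By \eqref{eq-euler}, at most $10$ exterior arcs share an edge with $\eta$. At most one of them meets $\eta$ twice. Hence $\eta$ consists of at most $11$ pieces.
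\end{proof}

Fix any vertex $o$ of $\mathcal C$, and in each sheet $R$ a vertex $o_R$ nearest to $o$. A vertex $w\in R$ is \emph{deep in $R$} if $d_R(o_R,w)>50$. An edge is \emph{inner} if both its ends are deep in one sheet. A sheet $R$ is a \emph{parent} of $R'\ne R$ if $R'$ contains a vertex deep in $R$.

\begin{proposition}\label{prop-sheets}
\begin{enumerate}[\rm(i)]
\item No vertex is deep in two sheets.
\item A sheet has at most one parent, and the parent is strictly closer to $o$.
\item The edges that are not inner form a forest.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{lem-excursion}, a geodesic from $o$ can enter $R$ only within weighted distance $11$ of $o_R$. So a geodesic to a deep vertex ends with a segment in $R$ of weight more than $39$. Of two such segments for distinct sheets, the shorter would be a piece.

(ii) Let $R'\neq R$, let $w\in R'$ be deep in $R$, and let $w'\in R'$ be arbitrary. A geodesic $[w',w]$ lies in $R'$, so it enters $R$ at a vertex $w_1$ with $d_R(w_1,w)<1$. A geodesic $[o,w']$ must meet $R$. Otherwise the lemma, applied to the path through $o_R,o,w',w_1$, would give $d_R(o_R,w)<12$. Let $[z_0,z_1]$ be its intersection with $R$. The lemma gives $d_R(o_R,z_0)\le11$ and $d_R(z_1,w_1)\le11$. Hence $d_R(z_0,z_1)>27$. In particular $R$ is strictly closer to $o$ than $w'$ is.

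Suppose $w'$ is deep in a third sheet $R''$, which $[o,w']$ enters at $z_2$. Since $[z_0,z_1]$ is not a piece, $z_0$ comes before $z_2$. The path $[z_2,z_0][z_0,w][w,w']$ meets $R''$ in $z_2$ and at most two pieces. By the lemma, $d_{R''}(z_2,w')\le24$. But this distance exceeds $39$.

(iii) Fill a simple cycle of $\mathcal C$ by a reduced diagram. Either there is one face, or by \eqref{eq-euler} some face has $e=1$ and $i\le3$. So the cycle contains a reduced path of weight more than $997$ in some sheet $R$. If it had no inner edge, it would stay in the ball of weighted radius $51$ about $o_R$. That ball is a tree of weighted diameter at most $102$.
\end{proof}

Say that $R$ \emph{owns} those of its edges that have an end deep in $R$. By (ii), an edge has at most one owner. The remaining edges of $R$ form a tree $B_R$, the ball of weighted radius $50$ about $o_R$. Each edge of $B_R$ is either unowned or owned by the parent of $R$. We can therefore assign data to edges by induction on the distance from $o$ to $R$, each time extending from $B_R$ to $R$.

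\subsection{Vanishing of the Bott class}\label{sec-vanish}

Let $P$ be the group generated by copies $H_e$ of $\F_2^r$, one for each edge of $\mathcal C$, subject to the following relations. For each sheet, parametrized by $\widetilde\Theta$, the groups of its edges commute, and the kernel of the sum of the maps $gm_e$ to $V$ is killed. These relations do not depend on the parametrization. Put
\[
\Gamma_0=P\rtimes\Lambda .
\]
This group is finitely generated and recursively presented. Each parametrized sheet gives a homomorphism $V\to P$. The one for $R_0$ is $J$-equivariant, so we obtain $V\rtimes J\to\Gamma_0$. Let $q_e\in\C P$ be the average over $H_e$.

\begin{lemma}\label{lem-free}
Let $\mathcal E$ be a set of edges at one vertex, no two of which lie in a common sheet. Then $\|\sum_{e\in\mathcal E}q_e\|\le2$ on $\ell^2P$.
\end{lemma}

\begin{proof}
Take the vertex as $o$, and let $e_1,e_2\in\mathcal E$ be distinct. Both are unowned. We construct a homomorphism $P\to H_{e_1}*H_{e_2}$ under which the edge groups of any one sheet go into one factor. Let it be the identity on $H_{e_1}$ and $H_{e_2}$, and trivial for the other unowned edges.

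When we reach $R$, the groups of $B_R$ already map into one factor. Indeed, if $R$ contains $e_1$ or $e_2$, it contains only one of them and has no parent. Otherwise all nontrivial values come from its parent. By (6), these maps are induced by a linear map from $V$ to that factor. Use it on the edges owned by $R$. All relations of $P$ then hold.

So $H_{e_1}$ and $H_{e_2}$ generate their free product. On its $\ell^2$ space, let $\chi$ project onto the words beginning with a letter of $H_{e_1}$. Both $q_{e_1}(1-\chi)$ and $\chi q_{e_2}$ have norm at most $2^{-r/2}$. Hence $\|q_{e_1}q_{e_2}\|\le2^{1-r/2}$. The sum therefore has norm at most $1+2|\mathcal S|\,2^{1-r/2}\le2$.
\end{proof}

\begin{proposition}\label{prop-vanish}
We have $\beta(x,y;1)=0$ in $K_0(C^*_r\Gamma_0)$.
\end{proposition}

\begin{proof}
Realize the regular representation on $\ell^2\Lambda\otimes\ell^2P$, where $av$, with $a\in P$ and $v\in\Lambda$, acts as $\sum_u\kb{u}{uv}\otimes{}^ua$. Fix $o$, and a parametrization of each sheet.

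\emph{The tower.} A \emph{cell} is the image $C$ of a set $\{g\}\times\Theta_N$ in a sheet $R$. Let $w_C$ be the normalized characteristic function of its vertices that are deep in $R$. By (4), at most $\sqrt{2N}$ vertices are omitted. By Proposition~\ref{prop-sheets}(i), the vectors $w_C$ are orthonormal.

For $K\in\{X,X',Y,Z,T\}$ put
\[
\widehat K=\sum\kb{w_C}{w_{C'}}\otimes q_{C,C'} .
\]
The sum runs over the lifted links $C\to C'$ of kind $K$ in all sheets. If $C$ has first coordinate $g$ and $C'$ has level $N'$, then $q_{C,C'}$ is the image in $\C P$ of $gq_{N'}g^{-1}$. The cells of one sheet span a copy of $\ell^2(J\times\{N\ge N_0\})\otimes\ell^2P$. On it, the $\widehat K$ are the matrices \eqref{eq-model} in the representation induced from $V$. So they satisfy the same relations.

Let $C_1\subset\Lambda$ be the cell $\{1\}\times\Theta_{N_0}$ of $R_0$. Then $u\mapsto uC_1$ is a bijection from $\Lambda$ to the cells of level $N_0$. Substitution in the defining relations shows that
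\[
\widehat W=\sum_u\kb{u}{w_{uC_1}}\otimes{}^uq_{N_0}
\]
completes a tower.

\emph{Approximating $\widehat K$.} Consider
\[
h_K=\frac1d\sum_{s\text{ of kind }K}q_{(1,s)}\,s\ \in\ \C\Gamma_0 .
\]
It acts as $\frac1d\sum\kb{u}{u'}\otimes q_e$, summed over the edges $e:u\to u'$ of kind $K$.

Two edges of the same colour at a vertex lie in no common sheet. By Lemma~\ref{lem-free}, the $q_e$ at any vertex have a sum of norm at most $4\Delta$. Root each tree of the forest in Proposition~\ref{prop-sheets}(iii), and split its edges into those pointing away from the root and those pointing towards it. Let $D$ be the sum of the terms $\kb{u}{u'}\otimes q_e$ in either part. One of $DD^*$ and $D^*D$ is diagonal, of norm at most $4\Delta$. So the forest contributes at most $4\sqrt\Delta/d\le\varepsilon$ to $h_K$.

Each cell is the source of one link of kind $K$ and the target of at most one. So we may compare the inner part of $h_K$ with $\widehat K$ link by link. First take all edges of a link, and decompose $\ell^2P$ under $gV_{N'}$. For the trivial character we get $A/d$, which is within $\varepsilon$ of $\kb{\one_C}{\one_{C'}}$. For any other character, fewer than $\varepsilon^2N'^2$ edges survive, by (5). The resulting matrix is dominated entrywise by that many rows of $A/d$, and has norm at most $3\varepsilon$ by (1). Compress to deep vertices and renormalize. For large $N_0$ we obtain $\|h_K-\widehat K\|\le5\varepsilon$.

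\emph{Approximating $\widehat W$.} The element $h=N_0^{-1}\sum_{v\in C_1}q_{N_0}v$ of $\C\Gamma_0$ acts as $\sum_u\kb{u}{\one_{uC_1}}\otimes{}^uq_{N_0}$. Let $h'$ be the part coming from the omitted vertices of the cells. By Cauchy--Schwarz,
\[
\|h'\xi\|^2\le\frac{\sqrt{2N_0}}{N_0^2}\sum_w\Big\langle\sum_{u:\,w\in uC_1}{}^uq_{N_0}\,\xi(w),\ \xi(w)\Big\rangle .
\]
Fix $w$. For each $u$ in the inner sum, choose a ray edge $e_u$ of the cell $uC_1$ at $w$. Then ${}^uq_{N_0}\le q_{e_u}$. By (2), in any sheet containing $e_u$ the vertex $w$ lies over the vertex of $\Theta_{N_0}$ corresponding to $u^{-1}w$. So the $e_u$ are distinct, and no two lie in a common sheet. By Lemma~\ref{lem-free}, $\|h'\|^2\le2\sqrt{2N_0}/N_0^2$. Also $h-h'$ differs from $\widehat W$ only by the normalization of orthogonal vectors. Hence $\|h-\widehat W\|\le\varepsilon$ for large $N_0$, and Proposition~\ref{prop-swindle} applies.
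\end{proof}

\subsection{Finite presentation}\label{sec-higman}

\begin{proposition}\label{prop-fp}
There is a group $\Gamma\supset\Gamma_0$ with a finite presentation that has $x,y$ among its generators and $[x,y]$ among its relators, and has the following property. Some connected cover $\bar\Sigma$ of the presentation complex $\Sigma$ carries a bounded integral $1$-cochain whose coboundary is the characteristic function of a single $2$-cell, lying over $[x,y]$.
\end{proposition}

\begin{proof}
\emph{A cochain for $\bar\Lambda$.} On the $\Z^2$-cover of $\Theta$, let $b_0$ be $1$ on the edges $(x^i,e)$ with $i>0$ and $e$ of kind $Y$, and $0$ elsewhere. It is pulled back from the square grid, where its coboundary is a single square.

We extend $b_0$ from $R_0$ to an integral cochain $b$ on the Cayley graph of $\bar\Lambda$, with $|b|\le1$, that is exact on every other sheet. Take $o\in R_0$, so that $R_0$ has no parent. Put $b=0$ on the unowned edges outside $R_0$. When we reach $R\ne R_0$, integrate $b$ over the tree $B_R$. By (4) the primitive is $1$-Lipschitz for the unweighted metric of $R$. Extend it to a $1$-Lipschitz function $R\to\Z$, and take the coboundary.

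Call a right action on a set $\Omega\times\Z$ \emph{bounded} if it commutes with translations and each group element changes the second coordinate, the \emph{height}, by a bounded amount. The free group on $\mathcal S$ acts boundedly on $\mathcal X=\bar\Lambda\times\Z$ by $(u,i)s=(us,i+b(u,s))$.

Let $\widehat\Lambda$ be defined like $\bar\Lambda$, but with voltages computed in the free group on $x$ and $y$. Represent $x$ and $y$ by based loops in $\Theta$ with these voltages. Then $\widehat\Lambda$ is recursively presented, and $\bar\Lambda=\widehat\Lambda/\langle\!\langle[x,y]\rangle\!\rangle$. The relators of $\widehat\Lambda$ project to null-homotopic loops in the grid, so they act trivially on $\mathcal X$. The word $[x,y]$ translates one fibre by $1$ and fixes all the others.

\emph{The embedding.} We use Higman's rope trick \cite{Hi}, leaving out the relator $[x,y]$. Let $\mathsf F$ be free on $\mathcal S$, $x$, $y$ and the elements of the groups $H_{(1,s)}$. It maps onto $\Gamma_0$, and onto $\widehat\Lambda$ by killing the $H_{(1,s)}$. Let $\mathsf N$ be the intersection of the two kernels. It is recursively enumerable and acts trivially on $\mathcal X$.

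A word that is trivial in $\Gamma_0$ is trivial in $\bar\Lambda$. So in $\widehat\Lambda$ it is a product of conjugates of $[x,y]^{\pm1}$. It follows that
\[
\Gamma_0=\mathsf F/\langle\!\langle\mathsf N,[x,y]\rangle\!\rangle .
\]

Let $L=\mathsf F*_{\mathsf N}\mathsf F'$ be the double. Let $\phi:L\to\mathsf F/\mathsf N$ be the projection on $\mathsf F$ and trivial on $\mathsf F'$. By \cite{Ol}, every finitely generated recursively presented group embeds without distortion in a finitely presented group. Embed $L$ in such a group $K$, and form the HNN extension
\[
\Gamma=\big\langle K\times\Gamma_0,\ t\ \big|\ t^{-1}lt=l\,\phi(l),\ l\in L\big\rangle .
\]
The following finitely many relators suffice: those of $K$, the commutators of generators of $K$ with generators of $\mathsf F$, the relators involving $t$ for generators of $L$, and $[x,y]$. Indeed, for $w\in\mathsf N$ the two copies of $w$ agree in $K$, and conjugating by $t$ gives $\phi(w)=1$.

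\emph{Extending the action.} Let $L$ act on $\mathcal X$ through $\phi$, and let $\eta$ be the height. As $L$ is undistorted, there is an integer $C_0$ with $|\eta(\xi l)-\eta(\xi)|\le C_0|l|_K$. On the induced $K$-set $\mathcal X\times_LK$ put
\[
\eta[\xi,k]=\min_{l\in L}\big(\eta(\xi l)+C_0|l^{-1}k|_K\big).
\]
This is finite, extends $\eta$, commutes with translations, and changes by at most $C_0$ under a generator. So it makes $\mathcal X\times_LK$ a bounded $K$-action. Let $\mathcal Y$ be the union of countably many copies of it and of the trivial action on $\Z$.

On $\mathcal X\sqcup\mathcal Y$, let $K$ act on $\mathcal Y$ only, and let the generators of $\Gamma_0$ act on $\mathcal X$ only. Compare the actions of $L$ by $l$ and by $l\phi(l)$. They arise from $\mathcal Y|_L$ by adding countably many trivial fibres and a copy of $\mathcal X$, respectively. Since $\mathcal Y|_L$ already contains infinitely many copies of both, there is an isomorphism between the two actions that preserves heights and commutes with translations. Let $t$ act by it.

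Now every relator of $\Gamma$ acts trivially, except $[x,y]$, which translates one fibre by $1$. So the set of fibres is a $\Gamma$-set and defines a cover of $\Sigma$. The changes of height form the required cochain. Keep the component containing the exceptional cell.
\end{proof}

\subsection{The manifold}\label{sec-manifold}

\begin{proof}[Proof of Theorem~\ref{thm-area}]
The relator $[x,y]$ gives a torus in $\Sigma$, and hence a map $T^n\to\Sigma\times T^{n-2}$. Since $n\ge4$, spin surgeries in dimensions $0$ and $1$ turn it into a map $M\to\Sigma\times T^{n-2}$ that is an isomorphism on fundamental groups. By bordism invariance, the reduced index of $M$ is the image of the product of the indices of $T^2$ and $T^{n-2}$. The first factor is $\pm\beta(x,y;1)$. As $C^*_r\Gamma_0\subset C^*_r\Gamma$, the index vanishes by Proposition~\ref{prop-vanish}.

It remains to show that $M$ is area-enlargeable. Let $b$ be the cochain of Proposition~\ref{prop-fp}. Define $\theta:\bar\Sigma\to D^2$ by wrapping each edge $e$ around the unit circle $b(e)$ times. Extend it with degree one over the exceptional cell, and with values in the circle over the others. Since $b$ is bounded, finitely many maps of cells suffice, and $\theta$ is uniformly continuous.

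Pull $\theta$ back to the corresponding cover $\bar M$ and smooth it. We obtain a Lipschitz map, again called $\theta$, with $|\theta|=1$ outside a compact set. Let $\varrho\ge1$ be a smooth proper Lipschitz function on $\bar M$, and put
\[
\psi=\sqrt\varrho\,\theta:\bar M\longrightarrow\R^2 .
\]
This map is proper. Near infinity it pulls the area form back to $\frac12\,d\varrho\wedge d\arg\theta$, so its area dilation is bounded.

Let $\widehat M$ be the cover corresponding to $\bar\Sigma\times\R^{n-2}$, with a smooth equivariant, hence Lipschitz, map $\psi':\widehat M\to\R^{n-2}$. The proper map $(\psi,\psi')$ factors through $\bar\Sigma\times\R^{n-2}$ up to proper homotopy. By bordism invariance its degree can be computed on the preimage of $T^n$. There only the exceptional cell contributes, so the degree is $\pm1$.

Given $\delta>0$, compose $\psi$ with a contraction $\R^2\to S^2$ of degree one that is constant near infinity. We obtain a Lipschitz map $f_1$ with area dilation less than $\delta$. Then compose $\psi'$ with a similar contraction onto $S^{n-2}$ to obtain $f_2$, with $\operatorname{Lip}f_2$ so small that $(f_1,f_2)$ has area dilation less than $2\delta$. Finally apply a fixed smooth map $S^2\times S^{n-2}\to S^n$ of degree one that collapses $S^2\vee S^{n-2}$. The composite is constant outside a compact set, has degree $\pm1$, and has area dilation $O(\delta)$.
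\end{proof}

\end{document}
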